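\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\begin{document}

\begin{center}
{\Large\bf On the phase boundary of Bose--Einstein condensation\\[2pt] in weakly interacting Bose gases in a random potential}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
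\end{center}

\begin{abstract}
\noindent We locate the zero-temperature transition between the insulating and the condensed phase of the disordered Bose--Hubbard model on $\Z^d$, $d\ge2$, at weak coupling. The coupling $g>0$ is fixed while the volume tends to infinity. The transition occurs at the density $g^{-1}(\ln(1/g))^{-d+o(1)}$ and is governed by a Poisson Boolean model built from the Lyapunov norm of the potential. Let $\cN$ be the integrated density of states and $\mu$ the chemical potential. Condensation is absent if $\cN(\mu)(2\ln(1/g))^d$ lies below the percolation threshold of that model, and present if it lies above its threshold for local uniqueness.
\end{abstract}

\section{Introduction}

Bose--Einstein condensation (BEC) is the macroscopic occupation of a one-particle state. For interacting continuum gases it was first proved in scaling limits \cite{LS}, and recently for dilute hard spheres in the thermodynamic limit \cite{OAI}. In a random potential, repulsion and disorder compete. Physicists expect a quantum phase transition from an insulator at low density, the Bose glass, to a condensate at high density \cite{FWGF}. The basic question is where this transition takes place.

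The subject goes back to Kac and Luttinger \cite{KL}, who considered the ideal gas among Poisson obstacles. There the Lifshitz tail forces condensation into a single localized state, as shown by Sznitman \cite{Sz} together with \cite{KPS}. Boccato, Kerner and Pechmann \cite{BKP} proved that this condensate survives interactions of strength $N^{-1}(\ln N)^{-2/d}$. With Spitzer \cite{BKPS}, they showed that stronger interactions exclude condensation into localized states, leaving open what happens to extended ones. In one dimension, there are results in the Gross--Pitaevskii limit \cite{SYZ} and for impenetrable bosons \cite{SW}. For a fixed interaction, the physics literature describes a gas that fills the rare wells of the potential and becomes coherent when tunnelling connects them \cite{Lu,Sh,FNP}. We know of no rigorous determination of the resulting phase boundary in dimension $d\ge2$.

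Our aim is to determine it for the lattice counterpart of the Kac--Luttinger gas, the Bose--Hubbard model with box disorder. Let $g$ be the coupling and $\ell=2\ln(1/g)$. We show that, for small $g$, the state of the gas at chemical potential $\mu$ is decided by the number $\cN(\mu)\ell^d$. If it is at most $(1-\varepsilon)\kappa_c$, the one-particle density matrix decays at a stretched exponential rate (Theorem~\ref{thm:absence}). If it is at least $(1+\varepsilon)\kappa_*$, there is BEC almost surely (Theorem~\ref{thm:bec}). Here $\kappa_c\le\kappa_*<\infty$ are the two standard thresholds of one continuum percolation model; their equality is discussed in Remark~\ref{rem:kappa}. In terms of the particle density, the transition lies at
\begin{equation}\label{eq:main}
\rho_c(g)=\frac{1}{g\,(\ln(1/g))^{d+o(1)}}\ ,\qquad g\to0\ ,
\end{equation}
see Theorem~\ref{thm:density}. In particular, at any given density, every sufficiently weak repulsion destroys the condensate of the ideal gas.

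Two inequalities carry the proof. The first is a bosonic analogue of the Simon--Lieb inequality \cite{Si,Li}, obtained by switching alternating paths as in monomer--dimer theory \cite{HL}. It lets us run the multiscale analysis of \cite{DK} on the many-body Green function. The second bounds this Green function from below, by adding one world line along a random route and estimating a second moment. Averaging over routes that rarely meet goes back to \cite{BPP,HM}. It was used for symmetry breaking in \cite{AMMSS,GS} and for the homogeneous Bose gas in \cite{OAI}. Our version uses imaginary time as an extra direction, which covers $d=2$, and it loses no power of $g$. This is why the two bounds meet at the same length $\ell$.

Section~\ref{sec:model} introduces the model. Sections~\ref{sec:wells} and~\ref{sec:ineq} contain the one-particle and many-particle estimates. We prove absence of condensation in Section~\ref{sec:absence}, condensation in Section~\ref{sec:bec}, and \eqref{eq:main} in Section~\ref{sec:density}.

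\section{The model}\label{sec:model}

\subsection{The underlying random model}

Fix $d\ge2$ and $W>0$. Let $(V_x)_{x\in\Z^d}$ be independent and uniform on $[0,W]$, and let
\[
(hf)(x)=(2d+V_x)f(x)-\sum_{y\sim x}f(y)\ .
\]
For finite $D\subset\Z^d$, let $h_D$ be the restriction of this matrix to $D$, $\lambda_1(D)$ its lowest eigenvalue, and $\cN_D(E)$ the number of its eigenvalues up to $E$. We write $|x|$ for the maximum norm, $B_t(x)=\{y\in\Z^d:|y-x|\le t\}$, and $B_t=B_t(0)$. A box is a product of integer intervals.

The integrated density of states $\cN(E)$ is the almost sure limit of $\cN_{B_L}(E)/|B_L|$. It is Lipschitz continuous by the Wegner estimate. For a cube $Q$ with $k^d$ sites, bracketing and a rank estimate give
\begin{equation}\label{eq:ids}
k^d\cN(E)-Ck^{d-1}\le\EE\,\cN_Q(E)\le(k+1)^d\cN(E)\ ,
\end{equation}
see \cite{Ki}. The Lifshitz tail \cite[Theorem~1.3]{BiK} reads
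\begin{equation}\label{eq:lifshitz}
-\ln\cN(E)=(c_{\rm L}+o(1))\,E^{-d/2}\ln(1/E)\ ,\qquad E\downarrow0\ ,
\end{equation}
with a constant $c_{\rm L}>0$.

Let $X_t$ be the random walk that jumps to each neighbour at rate one, and $H_y$ its hitting time of $y$. For $0\le\lambda\le1$ put
\[
\mathsf a_\lambda(x,y)=-\ln \mathrm E_x\big[e^{-\int_0^{H_y}(V_{X_t}+\lambda)\ud t};\,H_y<\infty\big]\ .
\]
This function obeys the triangle inequality and is at most $C|x-y|$. By Zerner's shape theorem \cite{Ze}, $\alpha_\lambda(x)=\inf_n\EE\,\mathsf a_\lambda(0,nx)/n$ extends to a norm on $\R^d$, and $\mathsf a_\lambda(0,x)/\alpha_\lambda(x)\to1$ almost surely as $|x|\to\infty$. We call $\alpha=\alpha_0$ the \emph{Lyapunov norm}. The infimum formula shows that $\alpha_\lambda\downarrow\alpha$ as $\lambda\downarrow0$. Using a finite net of points, we obtain for all $b,\delta>0$
\begin{equation}\label{eq:shape}
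\lim_{t\to\infty}\PP\big(|\mathsf a_\lambda(x,y)-\alpha_\lambda(x-y)|\le\delta t\text{ for all }x,y\in B_{bt}\big)=1\ .
\end{equation}

Now take a Poisson process of intensity $\kappa$ in $\R^d$ and join two points if $\alpha(x-y)\le1$. Let $\kappa_c\in(0,\infty)$ be the critical intensity for an infinite cluster. For $\kappa<\kappa_c$, the diameter of a typical cluster has an exponential tail \cite{Zi}.

Let $U_b$ be the event that some path of diameter at least $b$ starts in $[0,b]^d$, and that the starting points of any two paths of diameter at least $b$ which start in $[-10b,10b]^d$ are connected within $[-20b,20b]^d$. We let $\kappa_*$ be the smallest number such that $\lim_{b\to\infty}\PP(U_b)=1$ for all $\kappa>\kappa_*$. The usual Peierls arguments give $\kappa_c\le\kappa_*<\infty$.

\begin{remark}\label{rem:kappa}
For $\ell^p$ norms, $\kappa_*=\kappa_c$ is the continuum form of the Grimmett--Marstrand theorem \cite{GM}, see \cite[Chapter~10]{Pe}. That method relies on the lattice symmetries, which $\alpha$ shares, so it should apply to $\alpha$ as well. We have no reference for general norms and do not prove the equality here. We therefore keep both symbols. None of our statements assumes that they agree.
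\end{remark}

\subsection{The many-particle Hamiltonian}

For finite $D$ and $g>0$, consider on the bosonic Fock space over $\ell^2(D)$
\[
H_D=\sum_{x,y\in D}h(x,y)\,a_x^*a_y+\frac g2\sum_{x\in D}n_x(n_x-1)\ ,\qquad n_x=a_x^*a_x\ .
\]
Let $E_D(N)$ be its lowest eigenvalue with $N$ particles. For $\mu\ge0$ set
\[
K=K_D=H_D-\mu\sum_xn_x-E_0\ge0\ ,\qquad E_0=\min_N\big(E_D(N)-\mu N\big)\ .
\]
A \emph{ground state} is a normalized $\Psi\in\ker K$ with a definite particle number and nonnegative entries in the occupation basis. If $D$ is connected, it is unique and strictly positive in its sector. Its one-particle density matrix is $\gamma(x,y)=\ip{\Psi}{a_x^*a_y\Psi}$, and $\rho_x=\gamma(x,x)$. The thermodynamic limit is taken along $\Lambda_L=B_L$. BEC means that the largest eigenvalue $\|\gamma\|$ is of order $|\Lambda_L|$.

The function $\mu\mapsto E_0$ is concave and piecewise linear, and the particle number of the ground state increases at each of its kinks. We write $\gap_D$ for the distance from $\mu$ to the nearest kink. If $\gap_D>0$, the ground state is unique, and adding or removing a particle costs at least $\gap_D$.

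Given $0<\varepsilon<1$, we define $\ell$ and choose $\mu_\pm$ by
\begin{equation}\label{eq:mupm}
\ell=2\ln(1/g)\ ,\qquad \cN(\mu_-)=(1-\varepsilon)\kappa_c\,\ell^{-d}\ ,\qquad\cN(\mu_+)=(1+\varepsilon)\kappa_*\,\ell^{-d}\ .
\end{equation}

\begin{remark}
Throughout, $g$ is small and $o(1)$ refers to $g\to0$. Constants $c,C>0$ do not depend on $g$, $\mu$ or $L$. An event has \emph{overwhelming} probability if it fails with probability $O(\ell^{-k})$ for every $k$.
\end{remark}

\begin{remark}
The following heuristics explain \eqref{eq:mupm}. Wells with energy below $\mu$ have density $\cN(\mu)$ and hold about $1/g$ particles each. Two wells at $x$ and $y$ thus have Josephson energy $g^{-1}e^{-\alpha(x-y)}$, while changing the occupation of a well costs about $g$. Their phases should lock when $\alpha(x-y)<\ell$, and the gas should condense when such pairs percolate. A criterion of this type was introduced for hopping conductivity in \cite{AHL}.
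\end{remark}

\section{Wells and tunnelling}\label{sec:wells}

In this section $\cN(\mu_0)=\kappa\ell^{-d}$ for a fixed $\kappa>0$; later $\mu_0$ will be $\mu_-$ or $\mu_+$. We set
\[
R=\lceil\ln\ell\rceil\ ,\quad s=R^6\ ,\quad r=\lceil\ell^{1/4}\rceil\ ,\quad \eta=\ell^{-d-1}\ ,\quad E_1=R^{-1/d}\ .
\]
By \eqref{eq:lifshitz}, $\mu_0=R^{-2/d+o(1)}=o(E_1)$. We tile $\Z^d$ by cubes with $r^d$ sites, called \emph{cells}.

\begin{defn}
A site $x$ is \emph{low} if $\lambda_1(B_R(x))\le2E_1$, and \emph{deep} if $\lambda_1(B_s(x))\le\mu_0+2\eta$. The \emph{islands} are the connected components of the union of the cubes $B_{R^3}(x)$ over all low $x$.
\end{defn}

From \eqref{eq:ids} and \eqref{eq:lifshitz} we get
\begin{equation}\label{eq:lowdeep}
\PP(x\text{ is low})\le e^{-R^{1/3}}\ ,\qquad\PP(x\text{ is deep})\le Cs^d\ell^{-d}\ .
\end{equation}

\begin{lemma}\label{lem:islands}
With overwhelming probability, all islands meeting $B_{\ell^{d+2}}$ have diameter at most $s$, and the following holds for all $D\subset B_{\ell^{d+2}}$.
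\begin{enumerate}[(i)]
\item For $E\le E_1$ we have $\cN_D(E)\le\sum_I\cN_{D\cap I}(E+\eta)$, where $I$ runs over the islands.
\item If $D$ contains no deep site, then $h_D\ge\mu_0+\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
A larger island contains a chain of $R^2$ low sites with mutual distances above $2R$ and steps at most $CR^3$. These sites are low independently. Such a chain therefore exists with probability at most $\ell^C(CR^{3d}e^{-R^{1/3}})^{R^2}$.

Let $D'$ consist of the sites of $D$ at distance more than $R$ from all low sites. IMS localization into cubes $B_R(x)$ gives
\begin{equation}\label{eq:ims}
h_{D'}\ge2E_1-CR^{-2}\ge\tfrac32E_1\ .
\end{equation}
By the Combes--Thomas estimate \cite{Ki} on $D'$, a normalized eigenfunction of $h_D$ with eigenvalue at most $E_1$ is bounded by $\ell^Ce^{-cE_1R^3}$ outside the islands. This is smaller than any power of $\ell$, while $|D|\le\ell^C$. Restricting the span of these eigenfunctions to the islands thus changes Rayleigh quotients by less than $\eta$. Distinct islands are not adjacent, so min--max gives (i). If $\lambda_1(D\cap I)\le\mu_0+2\eta$, then every site of $I$ is deep. Hence (i) implies (ii).
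\end{proof}

The next lemma identifies $\cN$ with the density of wells. We call a deep site $x$ \emph{marginal} if $B_s(x)$ is not contained in a cell. By \eqref{eq:lowdeep}, marginal sites have expected density $O(s^{d+1}r^{-1}\ell^{-d})=o(\ell^{-d})$.

\begin{lemma}\label{lem:cells}
For a cell $\mathsf C$ and $|E-\mu_0|\le2\eta$ we have $\PP(\lambda_1(\mathsf C)\le E)=(\kappa+o(1))(r/\ell)^d$.
\end{lemma}

\begin{proof}
Call the probability $p$. The upper bound follows from \eqref{eq:ids} and the Lipschitz continuity of $\cN$.

Suppose $\cN_{\mathsf C}(E)\ge2$. The positive and negative parts of the second eigenfunction both have Rayleigh quotient at most $E$. So two disjoint subsets of $\mathsf C$ have $\lambda_1\le E$. By the van den Berg--Kesten inequality \cite{BK} for decreasing events, this has probability at most $p^2$. Hence $\EE\,\cN_{\mathsf C}(E)\le p+r^dp^2=(1+o(1))p$.

Apply Lemma~\ref{lem:islands}(i) at energy $E-\eta$ to a cube $D$ that is a union of cells and has side of order $\ell^{d+1}$. The sets $D\cap I$ contained in a cell $\mathsf C$ contribute at most $\cN_{\mathsf C}(E)$ in total. Any other set $D\cap I$ contributes at most its number of marginal sites. Taking expectations and using \eqref{eq:ids}, we find $\kappa\ell^{-d}\le(1+o(1))pr^{-d}+o(\ell^{-d})$.
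\end{proof}

We now show that tunnelling between wells is governed by $\alpha$, beginning with the upper bound.

\begin{lemma}\label{lem:green}
Let $\delta>0$. With overwhelming probability, for all $\mu\le\mu_0$, all $D\subset B_{\ell^2}$ with $h_D\ge\mu_0+\eta$, and all $x,y\in D$,
\[
(h_D-\mu)^{-1}(x,y)\le\exp\big(R^5-(1-\delta)\alpha(x-y)\big)\ .
\]
\end{lemma}

\begin{proof}
By monotonicity we may take $\mu=\mu_0$. Write $T_D=(h_D-\mu_0)^{-1}$, so that $T_D(x,y)\le\eta^{-1}$. Let $t=R^2$, $\delta'=\delta/10$ and $U(x)=\{y:\alpha(y-x)\le t\}$, and let $\sigma$ be the exit time from $U(x)$. Call $x$ \emph{clear} if $h_{U(x)}\ge E_1$ and
\[
\mathrm E_x\big[e^{-\int_0^\sigma V};X_\sigma=v\big]\le e^{-(1-\delta')t}\quad\text{for all }v\ .
\]
By \eqref{eq:shape}, \eqref{eq:lowdeep} and \eqref{eq:ims}, all sites of a given cube of side $t$ are clear with probability $1-o(1)$. For clear $x$, H\"older's inequality and $\mu_0/\delta'\le E_1/2$ give
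\[
\mathrm E_x\big[e^{-\int_0^\sigma(V-\mu_0)};X_\sigma=v\big]\le e^{-(1-\delta')^2t}\,(4d/E_1)^{\delta'}\ .
\]
Decomposing at time $\sigma$, we conclude
\begin{equation}\label{eq:clear}
T_D(x,u)\le\eta^{-1}e^{-(1-3\delta')t}\qquad\text{for clear $x$ and }u\notin U(x)\ .
\end{equation}

Let $U^+(x)=\{y:\alpha(y-x)\le t+\alpha(e_1)\}$. For $y\notin U^+(x)$, the last exit from $U^+(x)$ yields
\[
T_D(x,y)=\sum_{u\in U^+(x),\ v\notin U^+(x),\ u\sim v}T_D(x,u)\,T_{D\setminus U^+(x)}(v,y)\ ,
\]
where $u,v\in D$ and necessarily $u\notin U(x)$. Iterating produces a sum over chains $x=x_0,\dots,x_k$. Their steps have $\alpha$-length at most $t+C$, their points have mutual $\alpha$-distances above $t$, and $k+1\ge\alpha(x-y)/(t+C)$.

Tile space by cubes of side $t$. A chain determines one of at most $\ell^CC^k$ sequences of cubes, in which each cube occurs a bounded number of times. Being clear has a range of dependence of order $t$. For a given sequence, more than $\delta'k+R^2$ of its terms therefore contain a site that is not clear with probability at most $2^{k+1}o(1)^{\delta'k+R^2}$. So, with overwhelming probability, every chain has at most $\delta'k+R^2$ points that are not clear.

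Each step offers $Ct^d$ choices, and $Ct^d\eta^{-1}\le e^{\delta't}$. By \eqref{eq:clear}, the chains with $k$ steps contribute at most $\exp(CR^4-(1-5\delta')tk)$. Summing over $k$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:tunnel}
For $0<\theta<1$ there is $A\ge1$ such that, for every fixed $b$, the following holds with probability $1-o(1)$. For all $x,y\in B_{b\ell}$ with $\alpha(x-y)\le(1-\theta)\ell$,
\begin{equation}\label{eq:tunnel}
\mathrm E_x\big[e^{-\int_0^{H_y}V};\ H_y\le A\ell,\ X_t\in B_{A\ell}(x)\text{ for }t\le H_y\big]\ge e^{-(1-\theta/2)\ell}\ .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\lambda>0$ with $\alpha_\lambda\le(1+\theta/8)\alpha$. By \eqref{eq:shape} we may assume $\mathsf a_\lambda(x,y)\le(1-3\theta/4)\ell$ for all these pairs. Paths with $H_y>2\ell/\lambda$ contribute at most $e^{-2\ell}$ to $e^{-\mathsf a_\lambda(x,y)}$. For large $A$, so do paths that leave $B_{A\ell}(x)$ before time $2\ell/\lambda$. Discard both kinds and then drop $\lambda$ from the weight.
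\end{proof}

\section{Ground-state inequalities}\label{sec:ineq}

\subsection{Occupation numbers}

The first lemma is deterministic, and we shall also apply it to perturbed potentials.

\begin{lemma}\label{lem:apriori}
Let $\Psi$ be a ground state on $D$ for a potential $V\ge-v$, where $v\ge0$ and $g\le1$.
\begin{enumerate}[(i)]
\item $\rho_x\le(\mu+v)/g+1$, and $(h_D-\mu)\sqrt\rho\le0$ pointwise.
\item $h_D-\mu+2g\rho\ge0$ as an operator.
\item If $V\ge0$, then $gn_x\le K/2+\mu+3g$.
\item If $0\le V\le W+1$ and $D$ is connected, then $1+\rho_x\le C(1+\rho_y)$ for $x\sim y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Commuting $K$ with $a_x$ gives
\begin{equation}\label{eq:eom}
M_x\,a_x\Psi=\sum_{y\sim x}a_y\Psi\ ,\qquad M_x=K+2d+V_x-\mu+gn_x\ .
\end{equation}
Pair this with $a_x\Psi$ and use $K\ge0$. We get
\[
g\rho_x(\rho_x-1)+(2d+V_x-\mu)\rho_x\le\sum_{y\sim x}\sqrt{\rho_x\rho_y}\ ,
\]
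which at a maximum of $\rho$ yields the first bound in (i). Dropping the nonnegative interaction term $g\ip{\Psi}{n_x(n_x-1)\Psi}$ instead of estimating it yields the second.

Part (ii) follows from the double commutator identity, for real $f$,
\begin{equation}\label{eq:double}
\ip{a(f)\Psi}{Ka(f)\Psi}+\ip{a^*(f)\Psi}{Ka^*(f)\Psi}=\ip{f}{(h_D-\mu+2g\rho)f}\ .
\end{equation}
By (i), a ground state of $K-2gn_x$ has density at most $\mu/g+3$. Hence $K-2gn_x\ge-2\mu-6g$, which is (iii).

For (iv) we may assume $\rho_x\ge1$. The symmetric matrix $M_y$ has nonpositive off-diagonal entries. By \eqref{eq:eom}, it maps the strictly positive vector $a_y\Psi$ to a strictly positive vector. In that sector it is therefore positive definite, and its inverse has nonnegative entries. So $a_y\Psi\ge M_y^{-1}a_x\Psi$ entrywise, and
\[
\sqrt{\rho_x\rho_y}\ge\ip{a_x\Psi}{M_y^{-1}a_x\Psi}\ge\frac{\rho_x^2}{\ip{a_x\Psi}{M_ya_x\Psi}}\ .
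\]
By (iii), $M_y\le\frac32K+C$. By \eqref{eq:double}, the denominator is then at most $C\rho_x$.
\end{proof}

\begin{defn}
A cell $\mathsf C$ is a \emph{well} if $\lambda_1(\mathsf C)\le\mu_+-\eta$. Its \emph{centre} is a fixed site at which the lowest eigenfunction of $h_{\mathsf C}$ is maximal.
\end{defn}

\begin{lemma}\label{lem:filled}
Let $\mu\ge\mu_+$ and let $z$ be the centre of a well in $\Lambda_L$. Then, on $\Lambda_L$,
\[
(n_z+1)^{-1}\le g\,e^{2\sqrt\ell}\,(K+1)\ .
\]
\end{lemma}

\begin{proof}
Consider a ground state of $K+\eta n_z/2$. Testing Lemma~\ref{lem:apriori}(ii) with the lowest eigenfunction of the well shows that some site of the well has density at least $c\eta(1+\mu)/g$. By (iv), and since $r=o(\sqrt\ell)$, the density at $z$ is at least $\bar n:=(1+\mu)g^{-1}e^{-\sqrt\ell}$. It follows that
\[
K\ge\tfrac\eta2(\bar n-n_z)\ .
\]
Choose functions $\chi,\widetilde\chi$ of $n_z$ with $\chi^2+\widetilde\chi^2=1$ and slopes at most $C/\bar n$, such that $\chi=1$ below $\bar n/4$ and $\chi=0$ above $\bar n/2$. Only hopping terms at $z$ contribute to the IMS error, so
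\[
\tfrac14\eta\bar n\,\chi^2\le\chi K\chi\le K+C\bar n^{-2}\sum_{y\sim z}(n_z+n_y)\le C(K+1)\ .
\]
The last step uses Lemma~\ref{lem:apriori}(iii) and $g\bar n^2\ge1+\mu$. Finally, $(n_z+1)^{-1}\le\chi^2+4/\bar n$.
\end{proof}

\subsection{An upper bound for the Green function}

If $\gap_D>0$, define
\[
G_D(x,y;t)=\begin{cases}\ip{a_y^*\Psi}{e^{-tK}a_x^*\Psi}\ ,&t>0\ ,\\ \ip{a_x\Psi}{e^{tK}a_y\Psi}\ ,&t<0\ ,\end{cases}
\qquad T_D(x,y)=\int_\R G_D(x,y;t)\ud t\ .
\]
Both are nonnegative and symmetric in $x,y$. For $\mu\le1$, Lemma~\ref{lem:apriori}(i) gives
\begin{equation}\label{eq:Tbound}
G_D\le\frac2g\ ,\qquad T_D\le\frac{4}{g\,\gap_D}\ .
\end{equation}
If $h_D>\mu$, the ground state is the vacuum and $T_D=(h_D-\mu)^{-1}$.

\begin{prop}[Simon--Lieb inequality]\label{prop:SL}
Let $x\in B\subset Q$ and $y\in Q$, with $\gap_B,\gap_Q>0$. Let $\partial$ be the set of pairs $u\sim v$ with $u\in B$, $v\in Q\setminus B$. Then
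\begin{equation}\label{eq:SL}
T_Q(x,y)\le\one_{y\in B}\,T_B(x,y)+\sum_{(u,v)\in\partial}T_B(x,u)\,T_Q(v,y)\ .
\end{equation}
If $y\notin B$ and $\mu\le1$, the ground state on $Q$ also satisfies
\begin{equation}\label{eq:SLgamma}
\gamma(x,y)\le\frac2g\sum_{(u,v)\in\partial}T_B(x,u)\ .
\end{equation}
\end{prop}

\begin{proof}
We start with an inequality for permanents. Let $\mathsf A$ be a nonnegative matrix with zero diagonal on a finite set $I$. For $J\subset I$, let $Z_J$ be the permanent of $1+\mathsf A$ restricted to $J$. Let $Z_J(i,j)$ be the permanent after also deleting column $i$ and row $j$. We claim that, for $i\in J$,
\begin{equation}\label{eq:perm}
Z_I(i,j)\,Z_J\le\one_{j\in J}\,Z_J(i,j)\,Z_I+\sum_{u\in J,\ v\notin J}Z_J(i,u)\,\mathsf A_{uv}\,Z_I(v,j)\ .
\end{equation}
A term on the left is a pair of matchings of rows to columns, $\pi$ on $I$ and $\pi'$ on $J$. Start at column $i$ and follow edges of $\pi'$ and $\pi$ alternately. This path either ends at row $j$, or it arrives at a row $u\in J$ that $\pi$ matches to a column $v\notin J$. Exchange the edges of $\pi$ and $\pi'$ along the path up to that row, and in the second case split off the edge $(u,v)$. The result is a term on the right with the same weight. The map is injective, because the same alternating path can be traced in the image. This proves \eqref{eq:perm}.

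Next we write the Bose gas as a limit of permanents. Fix $\beta>0$, a large integer $m$, and put $\epsilon=\beta/m$ and $S=\lceil1/(\epsilon g)\rceil$. Let $\mathsf b=1-\epsilon(h_Q-\mu)$, a nonnegative matrix. Take $I=Q\times(\Z/m\Z)\times\{1,\dots,S\}$, whose coordinates we call site, layer and slot. Let $\mathsf A$ have entry $\mathsf b(x,y)/S$ from each vertex over $(x,k)$ to each vertex over $(y,k+1)$. Let $J$ be the part of $I$ over $B$.

The permanent $Z_I$ sums over families of disjoint cycles. Group them by the number $n$ of slots used over each $(x,k)$. The second quantization $\Gamma(\mathsf b)$ has, as matrix elements, permanents of $\mathsf b$ with repeated rows and columns, divided by $\sqrt{n!}$ for each site on either side. Hence each $(x,k)$ contributes the factor
\[
\binom Sn S^{-n}n!=\prod_{j<n}(1-j/S)=:w_S(n)\ ,\qquad\text{so that}\qquad Z_I=\operatorname{tr}\Big(\Gamma(\mathsf b)\prod_xw_S(n_x)\Big)^m\ .
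\]
The quantity $Z_I(i,j)$ sums over a path from $i$ to $j$ together with disjoint cycles. If $i$ and $j$ lie in different layers, the same count gives the factor $\sqrt{n+1}\,w_S(n+1)$ at $i$ and $S^{-1}\sqrt{n+1}\,w_S(n+1)$ at $j$, where $n$ counts the other occupied slots. These are the insertions of $a^*$ and of $S^{-1}a$.

Let $m\to\infty$. The Lie product formula applies in each sector, and $w_S(n)\le e^{-n(n-1)/2S}$ dominates the sum over sectors. Thus $SZ_I(i,j)/Z_I$ converges to the time-ordered Green function $G_Q^\beta$ at inverse temperature $\beta$, and likewise for $J$. Multiply \eqref{eq:perm} by $S/(Z_IZ_J)$. The sum over the slots of $u$ and $v$ leaves a factor $\epsilon$ for each layer. The two layers in which times coincide contribute $O(\epsilon)$; here we use $Z_J(i,i)\le Z_J$ and its analogue for $I$. For $0<|t|<\beta/2$ we obtain
\[
G_Q^\beta(x,y;t)\le\one_{y\in B}\,G_B^\beta(x,y;t)+\sum_{(u,v)\in\partial}\int_{-\beta/2}^{\beta/2}G_B^\beta(x,u;t')\,G_Q^\beta(v,y;t-t')\ud t'\ .
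\]
Since both gaps are positive, $G_B^\beta$ decays exponentially in $|t'|$ and $G_Q^\beta$ is bounded, uniformly for $\beta\ge1$. So we may let $\beta\to\infty$. Integrating over $t$ gives \eqref{eq:SL}. Letting $t\uparrow0$ and using \eqref{eq:Tbound} gives \eqref{eq:SLgamma}.
\end{proof}

The same representation lets us pass between the two ensembles.

\begin{lemma}\label{lem:convex}
Almost surely, for all $L,N\ge1$, there is $\mu>0$ with $\gap_{\Lambda_L}>0$ at which the ground state has $N$ particles.
\end{lemma}

\begin{proof}
We must show that $E(N)=E_{\Lambda_L}(N)$ is strictly convex. Use the graph above with $\mu=0$ and with layers $0,\dots,m$ that are not closed into a circle. Let $Y_N$ be the total weight of $N$ disjoint paths from the first layer to the last. Such a family is a matching of rows to columns, with unused inner vertices matched to themselves.

Superpose a matching with $N+1$ paths and one with $N-1$ paths. The first has more edges, so some alternating path begins and ends with one of its edges. This path joins the first layer to the last. Switching it gives two matchings with $N$ paths each. The switch can be undone once the starting vertex of the path is known, so $Y_{N+1}Y_{N-1}\le NY_N^2$.

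As $m\to\infty$, $S^{-N}Y_N$ tends to $\ip{u_N}{e^{-\beta H}u_N}$, where $u_N(n)=\prod_x(n_x!)^{-1/2}>0$. Letting $\beta\to\infty$ gives $E(N+1)+E(N-1)-2E(N)\ge0$. This expression is real analytic in $V\in\R^{\Lambda_L}$, and it tends to $g$ as a single $V_x\to-\infty$. Hence it is almost surely nonzero.
\end{proof}

\subsection{A lower bound for the Green function}

Fix $\tau\ge2$. For centres $z,z'$ of wells in $\Lambda_L$, let $\mathcal P_{zz'}$ be a set of paths $\omega:[0,\tau]\to\Lambda_L$ that equal $z$ on $[0,1]$ and $z'$ on $[\tau-1,\tau]$. Let $Z_{zz'}$ be its mass under the Feynman--Kac measure of $e^{-\tau h}$.

\begin{prop}\label{prop:second}
Let $\mu\ge\mu_+$ and let $\Psi$ be a ground state on $\Lambda_L$. Let $(z_0,\dots,z_m)$ be a random sequence of centres with fixed ends $z_0=x$, $z_m=y$ and with $Z_{z_{k-1}z_k}>0$. Let $(z_k')$ be an independent copy. Put $\vartheta_k=1$ if no path of $\mathcal P_{z_{k-1}z_k}$ meets a path of $\mathcal P_{z'_{k-1}z'_k}$, and otherwise
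\[
\vartheta_k=e^{g\tau}+\one\{z_{k-1}=z_{k-1}',\ z_k=z_k'\}\ \frac{g\,e^{2\sqrt\ell+3g\tau}}{Z_{z_{k-1}z_k}}\ .
\]
Then
\[
\ip{a_x^*\Psi}{e^{-m\tau K}a_y^*\Psi}\ge\Big(\mathrm E\prod_{k=1}^m\vartheta_k\Big)^{-1}\ .
\]
\end{prop}

\begin{proof}
Let $\mathsf W$ be the Feynman--Kac measure of $e^{-\tau(h_{\Lambda_L}-\mu)}$. Equip finite families $X$ of paths with the measure $\mathrm dX=\sum_N\mathsf W^{\otimes N}/N!$. Let $X^-$ and $X^+$ be the occupation vectors of the initial and final points, write $n!=\prod_xn_x!$, and set
\[
U(X)=g\sum_{\{\omega,\omega'\}\subset X}\int_0^\tau\one\{\omega(t)=\omega'(t)\}\ud t-\tau E_0\ .
\]
Sums over members of $X$ run over their labels. We use the two identities
\begin{gather}
\ip{n}{e^{-\tau K}n'}=\sqrt{n!\,n'!}\int\one\{X^-=n,\ X^+=n'\}\,e^{-U(X)}\ud X\ ,\label{eq:FK}\\
\int\sum_{\omega\in X}F(\omega,X-\omega)\ud X=\iint F(\omega,Y)\,\mathsf W(\mathrm d\omega)\ud Y\ .\label{eq:mecke}
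\end{gather}
For $\mathbf X=(X_1,\dots,X_m)$ and vectors $\Phi,\Phi'$, define
\[
w_{\Phi,\Phi'}(\mathbf X)=\Phi(X_1^-)\,\Phi'(X_m^+)\prod_{k<m}\one\{X_k^+=X_{k+1}^-\}\prod_{k\le m}\sqrt{X_k^-!\,X_k^+!}\;e^{-U(X_k)}\ .
\]
By \eqref{eq:FK} its integral is $\ip{\Phi}{e^{-m\tau K}\Phi'}$. Put $\Psi_x(n)=\Psi(n-\delta_x)$, a unit vector with $\Psi_x\le a_x^*\Psi$ entrywise. Let $w=w_{\Psi,\Psi}$ and $w^+=w_{\Psi_x,\Psi_y}$.

Let $q_k$ be the indicator of $\mathcal P_{z_{k-1}z_k}$ divided by its $\mathsf W$-mass $e^{\mu\tau}Z_{z_{k-1}z_k}$. We add one path to each $X_k$ and forget which one it was:
\[
f(\mathbf X)=\mathrm E\sum_{\omega_1\in X_1,\dots,\omega_m\in X_m}\ \prod_kq_k(\omega_k)\;w(X_1-\omega_1,\dots,X_m-\omega_m)\ .
\]
By \eqref{eq:mecke}, $\int f=\int w=1$. Moreover $f>0$ implies $w^+>0$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
1\le\int w^+\int\frac{f^2}{w^+}\le\ip{a_x^*\Psi}{e^{-m\tau K}a_y^*\Psi}\int\frac{f^2}{w^+}\ .
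\end{equation}
Expanding the square, we have $\int f^2/w^+=\mathrm E\ip{\Psi_x}{\mathcal T_1\cdots\mathcal T_m\Psi_y}$, where
\begin{align*}
\mathcal T_k(n,n')={}&s_{k-1}(n)\,s_k(n')\int\one\{X^-=n,\ X^+=n'\}\\
&\times\sum_{\omega,\omega'\in X}q_k(\omega)\,q_k'(\omega')\,e^{U(X)-U(X-\omega)-U(X-\omega')}\ud X
\end{align*}
and $s_k(n)^2=(n-\delta_{z_k})!\,(n-\delta_{z_k'})!/n!$. It remains to show $\|\mathcal T_k\|\le\vartheta_k$. We split the sum according to whether $\omega$ and $\omega'$ carry the same label.

\emph{Distinct labels.} Write $X=Y+\omega+\omega'$. The exponent equals $-U(Y)+g\int\one\{\omega=\omega'\}\ud t$. Apply \eqref{eq:mecke} twice. The integral over $\omega,\omega'$ gives a number at most $e^{g\tau}$, which equals one if the paths cannot meet. By \eqref{eq:FK}, what remains is $\mathcal D_{k-1}^*e^{-\tau K}\mathcal D_k$. Here $\mathcal D_k$ maps the basis vector $n$ to $n-\delta_{z_k}-\delta_{z_k'}$, or to zero if this is not an occupation vector, multiplied by
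\[
\frac{s_k(n)}{\sqrt{(n-\delta_{z_k}-\delta_{z_k'})!}}=\begin{cases}1\ ,&z_k\ne z_k'\ ,\\ \sqrt{1-1/n_{z_k}}\ ,&z_k=z_k'\ .\end{cases}
\]
So $\mathcal D_k$ is a contraction, and this part has norm at most the first term of $\vartheta_k$.

\emph{Equal labels.} This part vanishes unless both copies make the same step, say from $z$ to $z'$. Write $X=Y+\omega$. The exponent equals $-U(Y)+g\int n^Y_{\omega(t)}(t)\ud t$, where $n^Y(t)$ is the occupation vector of $Y$ at time $t$. Also $s_{k-1}(n)/\sqrt{(n-\delta_z)!}=n_z^{-1/2}$. Up to the shifts by $\delta_z$ and $\delta_{z'}$, this part is therefore the average, with respect to the probability measure $q_k\mathsf W$, of
\[
\frac{e^{3g\tau}}{Z_{zz'}}\,(n_z+1)^{-1/2}\ \mathrm T\!\exp\Big(-\int_0^\tau K^{(\omega(t))}\ud t\Big)\,(n_{z'}+1)^{-1/2}\ ,
\]
where $K^{(u)}=K-gn_u+\mu+3g$ and $\mathrm T$ denotes time ordering. By Lemma~\ref{lem:apriori}(iii), $K^{(u)}\ge K/2\ge0$. The ordered exponential is thus a contraction placed between $e^{-K^{(z)}}$ and $e^{-K^{(z')}}$. By Lemma~\ref{lem:filled},
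\[
\big\|(n_z+1)^{-1/2}e^{-K^{(z)}}\big\|^2\le g\,e^{2\sqrt\ell}\sup_{t\ge0}(1+2t)e^{-2t}=g\,e^{2\sqrt\ell}\ ,
\]
and the same holds at $z'$. This gives the second term of $\vartheta_k$.
\end{proof}

\section{Proof of the absence of condensation}\label{sec:absence}

In this section $\mu_0=\mu_-$ and $0\le\mu\le\mu_-$. All estimates are uniform in $\mu$. We first need a Wegner estimate for the interacting system.

\begin{lemma}\label{lem:wegner}
For finite $D$ and $0<\sigma\le1$ we have $\PP(\gap_D\le\sigma)\le C\sigma|D|^2/g$.
\end{lemma}

\begin{proof}
Adding a constant $t$ to $V$ translates all kinks by $t$. By Lemma~\ref{lem:apriori}(i), a kink within $\sigma$ of $\mu$ is one of the first $3|D|/g$ kinks. So on each line parallel to $(1,\dots,1)$, the event occupies a set of $t$ of measure at most $6\sigma|D|/g$. The cube $[0,W]^D$ is swept out by such lines starting from its $|D|$ faces $\{V_x=0\}$.
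\end{proof}

In particular, for fixed $\mu$ all gaps are almost surely positive. Put $L_0=\lceil\ell R^4\rceil$. The constant $\kappa_c$ enters through the following lemma.

\begin{lemma}\label{lem:initial}
With overwhelming probability, for all boxes $Q\subset B_{L_0}$ and all $x,y\in Q$,
\[
T_Q(x,y)\le\exp\big(C\ell-c|x-y|/R^2\big)\ .
\]
\end{lemma}

\begin{proof}
Choose $\kappa'>(1-\varepsilon)\kappa_c$ and $0<\theta<1$ with $\kappa'(1+2\theta)^d<\kappa_c$. Link two deep sites if their $\alpha$-distance is at most $(1+\theta)\ell$. We claim that the following hold with overwhelming probability.
\begin{enumerate}[(a)]
\item Every linked cluster meeting $B_{L_0}$ has diameter at most $\ell R^2$.
\item $B_{L_0}$ contains at most $\ell^{1/3}$ deep sites.
\item $\gap_B\ge ge^{-\sqrt\ell}$ whenever $B$ is a box in $B_{L_0}$ with at most $\ell^{1/3}$ sites removed.
\end{enumerate}
For (a), use Lemma~\ref{lem:cells} to couple $V$ with a Poisson process of intensity $\kappa'\ell^{-d}$, so that every cell with $\lambda_1\le\mu_-+2\eta$ contains a Poisson point. For fixed $b$, a region of diameter $Cb\ell$ contains no marginal site with probability $1-o(1)$. In that case, linked deep sites in the region lie in cells whose Poisson points have $\alpha$-distance at most $(1+2\theta)\ell$. This Poisson model is subcritical. So the probability that a linked chain leads from a given cube of side $b\ell$ to distance $b\ell$ is as small as we like, if $b$ and then $\ell$ are large. These events have bounded range of dependence on the scale $b\ell$. A Peierls argument shows that (a) fails with probability at most $\ell^Ce^{-cR^2}$.

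For (b), split $B_{L_0}$ into $(2s+1)^d$ classes within which sites are deep independently. By \eqref{eq:lowdeep}, the number of deep sites in a class is binomial with mean at most $R^C$, which implies (b). For (c), there are at most $\exp(C\ell^{1/3}\ln\ell)$ sets $B$, and we apply Lemma~\ref{lem:wegner} to each.

Assume (a)--(c), Lemma~\ref{lem:islands}, and Lemma~\ref{lem:green} with $\delta=\theta/4$. Let $P$ be the set of deep sites in $Q$ and $D=Q\setminus P$. Then $h_D\ge\mu_-+\eta$, so Lemma~\ref{lem:green} bounds $T_D$.

Take $x\in P$, let $\mathcal C$ be the part of its cluster in $Q$, and put $B=D\cup\mathcal C$. By \eqref{eq:Tbound}, (c) and $g^{-2}=e^\ell$, we have $T_B\le4e^{\ell+\sqrt\ell}$. For $u\in D$ let $\xi(u)$ be the $\alpha$-distance from $u$ to $\mathcal C$. Applying \eqref{eq:SL} to $u\in D\subset B$ gives
\begin{equation}\label{eq:hop}
T_B(x,u)\le\exp\big(\ell+2\sqrt\ell-(1-\theta/4)\,\xi(u)\big)\ .
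\end{equation}
If $u\in B$ is adjacent to some $v\in P\setminus\mathcal C$, then $u\in D$ and $\xi(u)\ge(1+\theta)\ell-C$. The right side of \eqref{eq:hop} is then at most $e^{-\theta\xi(u)/8}$, and $|x-v|\le CR^2\xi(u)$ by (a). With $\varphi(x)=e^{-c|x|/R^2}$ and $c$ small, we conclude that
\[
\sum_{(u,v)\in\partial}\frac{T_B(x,u)}{\varphi(x-v)}\le\frac12\ ,\qquad T_B(x,y)\le e^{C\ell}\varphi(x-y)\quad\text{for all }y\in B\ .
\]
Fix $y\in Q$ and let $M=\max_{x\in P}T_Q(x,y)/\varphi(x-y)$. Inequality \eqref{eq:SL} for $B\subset Q$ gives $M\le e^{C\ell}+M/2$. This proves the claim for $x\in P$. For $x\in D$, apply \eqref{eq:SL} once more to $D\subset Q$ and use Lemma~\ref{lem:green}.
\end{proof}

\begin{defn}
Let $L_k=8^kL_0$ and $m_k=2^k\ell R$. A site $x$ is \emph{$k$-regular} if, for every box $Q$ with $x\in Q\subset B_{L_k}(x)$,
\[
2d\sum_{u\in Q,\ |u-x|=L_k}T_Q(x,u)\le e^{-m_k}\ .
\]
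\end{defn}

\begin{prop}\label{prop:msa}
For all $k\ge0$, the probability $p_k$ that a site is not $k$-regular is at most $2^{-2^k}$.
\end{prop}

\begin{proof}
Suppose that no two irregular sites at scale $k$ in $B_{L_{k+1}}$ are more than $2L_k$ apart. Suppose also that $\gap_Q\ge e^{-m_k}$ for all boxes $Q\subset B_{L_{k+1}}$.

If $x,y\in Q$ and $|x-y|>2L_k$, one of the two is $k$-regular, say $x$. Then \eqref{eq:SL} with $B=Q\cap B_{L_k}(x)$ gives $T_Q(x,y)\le e^{-m_k}T_Q(v,y)$ for some $v\in Q$ with $|v-x|\le L_k+1$. Starting from distance $8L_k$, we can do this four times. By \eqref{eq:Tbound}, $T_Q(0,u)\le4g^{-1}e^{-3m_k}$ for $|u|=L_{k+1}$. Hence the origin is $(k+1)$-regular.

Independence and Lemma~\ref{lem:wegner} now give
\[
p_{k+1}\le(17L_k)^{2d}p_k^2+CL_k^{4d}g^{-1}e^{-m_k}\ .
\]
So $P_k=(272L_k)^{2d}p_k$ satisfies $P_{k+1}\le P_k^2/2+e^{-m_k/2}$. Lemma~\ref{lem:initial} gives $P_0\le1/2$, and $P_k\le2^{-2^k}$ follows by induction.
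\end{proof}

\begin{theorem}[Absence of BEC]\label{thm:absence}
For every $0<\varepsilon<1$ there is $g_0>0$ such that the following holds for $0<g<g_0$ and $0\le\mu\le\mu_-$. There are $C_g,c_g>0$ such that the ground state on $\Lambda_L$ satisfies
\[
\EE\,\gamma(x,y)\le C_g\exp\big(-c_g|x-y|^{1/3}\big)\qquad\text{for all $L$ and all }x,y\in\Lambda_L\ .
\]
Almost surely, $\|\gamma\|\le C_g(\ln L)^{4d}$ for all large $L$.
\end{theorem}

\begin{proof}
If $x$ is $k$-regular and $|x-y|>L_k$, then \eqref{eq:SLgamma} gives $\gamma(x,y)\le2g^{-1}e^{-m_k}$. In any case $\gamma(x,y)\le2/g$. Since $2^k=(L_k/L_0)^{1/3}$, Proposition~\ref{prop:msa} yields the first claim.

Now choose $k$ with $L_k$ of order $(\ln L)^4$. By the Borel--Cantelli lemma, all sites of $\Lambda_L$ are $k$-regular for large $L$. Every row sum of $\gamma$ is then at most $C_gL_k^d$.
\end{proof}

\section{Proof of Bose--Einstein condensation}\label{sec:bec}

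To use Proposition~\ref{prop:second}, we need random routes in space-time that avoid bad regions and rarely meet. We construct them for site percolation, combining the multiscale randomization of \cite{BPP,HM} with Lipschitz percolation \cite{DDGHS}.

Let the sites of $\Z^d$ be closed independently with probability $p$, and open otherwise. For a large integer $n$, let $\mathcal V_n$ be the set of $v=(M,v_\perp)\in\Z^d$ with $n\le M\le2n$ and $|v_\perp|\le n/2$.

\begin{defn}
A \emph{route} from $X\in B_n$ to $X+v$ is a sequence $(Y_i,t_i)_{0\le i\le M}$ of open sites $Y_i\in B_{4n}$ and integers $t_i$. We require that it leads from $(X,0)$ to $(X+v,4n)$, that $Y_i$ has first coordinate $X_1+i$, and that $|Y_{i+1}-Y_i|\le2$ and $1\le t_{i+1}-t_i\le5$. The \emph{overlap} $O$ of two routes is the number of $i$ with $|Y_i-Y_i'|\le300$ and $|t_i-t_i'|\le300$.
\end{defn}

\begin{lemma}\label{lem:routes}
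There are $p,\sigma>0$, depending only on $d$, such that the following holds almost surely for all large $n$ and all $v\in\mathcal V_n$. For at least a quarter of the sites $X\in B_n$, there is a probability measure on routes from $X$ to $X+v$ under which two independent routes satisfy $\mathrm E\,e^{\sigma O}\le100$.
\end{lemma}

\begin{proof}
\emph{Base paths.} For $j\ge0$ and $k\ge1$ with $(k+1)2^j\le M$, let $U_{j,k}$ be independent and uniform on $[-1,1]^d$. Set
\[
\xi_i=\frac1{60}\sum_{j,k}2^{3j/4}\,U_{j,k}\,\big(1-|2^{-j}i-k|\big)_+\ .
\]
Then $\xi_0=\xi_M=0$, $|\xi_{i+1}-\xi_i|\le1/4$ and $|\xi_i|\le Cn^{3/4}$. Let $(y_i,t_i)\in\Z^{d-1}\times\Z$ be the integer part of $(X_\perp,0)+(i/M)(v_\perp,4n)+\xi_i$. For two independent copies put
\[
\chi_i=\one\{|t_i-t_i'|\le300\}\ ,\qquad D_i=|y_i-y_i'|\ ,\qquad w_i=\chi_i2^{-D_i}\ .
\]
Let $\mathcal F_i$ be generated by the coefficients, in both copies, whose tent function does not vanish on $[0,i]$. Let $i'>i$ and suppose $a=\min(i'-i,M-i')\ge2$. Some tent with $a/4<2^j\le a/2$ is supported in $[i,M]$ and is at least $1/2$ at $i'$. Integrating over its coefficient shows $\mathrm E[w_{i'}\mid\mathcal F_i]\le Ca^{-3d/4}$. As $d\ge2$, these bounds have a sum over $i'$ that is bounded uniformly in $i$ and $M$. Expanding the product $\prod_i(1+(e^\lambda-1)w_i)$ and conditioning successively, we find $\lambda=\lambda(d)>0$ with
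\begin{equation}\label{eq:khas}
\mathrm E\exp\Big(\lambda\sum_iw_i\Big)\le2\ .
\end{equation}

\emph{Avoiding closed sites.} Fix a base path. For $0\le i\le M$ and $j\ge0$, identify $(i,j)$ with the site $(X_1+i,y_i)+je_2$. An admissible path starts at height $j=0$. It may step up by one from a closed site, or step from $(i,j)$ to $(i\pm1,j-1)$ if $j\ge1$. Let $F(i)$ be the greatest height that admissible paths reach in column $i$. Then $(i,F(i))$ is open and $|F(i+1)-F(i)|\le1$.

Call $(i,u)$ a \emph{spike} if a self-avoiding admissible path with $u\ge1$ upward steps ends in column $i$. Such a path has at most $2u$ steps and stays in the columns $[i-u,i+u]$. So a spike has probability at most $(Cp)^u$, and spikes with disjoint column intervals are independent. If $F(i)\ge1$, there is a spike $(i,u)$ with $u\ge F(i)$.

Call the base path \emph{proper} if $F(0)=F(M)=0$ and $F\le\sqrt n$. For small $p$ and large $n$, a given base path is proper with probability at least $0.99$. The sites $Y_i=(i,F(i))$ and the times $t_i$ then form a route.

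\emph{Overlap.} An index counted by $O$ has $\chi_i=1$ and $D_i\le300+\max(F(i),F'(i))$. Let $O_1$ count the $i$ with $\chi_i=1$ and $1\le D_i-300\le F(i)$. Each such $i$ carries a spike with $u\ge D_i-300$. By the Vitali covering lemma, some of these spikes have disjoint intervals and satisfy $O_1\le9\sum u$. Averaging over the percolation configuration gives, for $\sigma\le1$ and small $p$,
\[
\EE\,e^{2\sigma O_1}\le\prod_{i:\,\chi_i=1}\ \prod_{u\ge\max(1,D_i-300)}\big(1+e^{18u}(Cp)^u\big)\le\exp\Big(Cp\sum_iw_i\Big)\ .
\]
The same holds for $F'$, and at most $C\sum_iw_i$ indices have $\chi_i=1$ and $D_i\le300$. By the Cauchy--Schwarz inequality and \eqref{eq:khas}, for small $p$ and $\sigma$,
\[
\EE\,\mathrm E\big[e^{\sigma O};\text{ both base paths are proper}\big]\le2\ .
\]

\emph{Conclusion.} Call $X$ successful if at least half of the base paths are proper and the inner expectation is at most $25$. By Markov's inequality, this has probability at least $1/2$. For successful $X$, conditioning on properness gives the required measure.

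Success depends only on the sites within $Cn^{3/4}$ of the segment from $X$ to $X+v$. For fixed $v$, the dependency graph of these events thus has degree at most $Cn^{d-1/4}$. Hoeffding's inequality for dependency graphs \cite{Ja} shows that fewer than a quarter of the $X$ are successful with probability at most $e^{-cn^{1/4}}$. We sum over $v$ and apply the Borel--Cantelli lemma.
\end{proof}

\begin{theorem}[BEC]\label{thm:bec}
For every $0<\varepsilon<1$ there is $g_0>0$ such that the following holds for $0<g<g_0$, with a constant $c_g>0$. Almost surely, for all large $L$ and simultaneously for all $\mu\ge\mu_+$, every ground state on $\Lambda_L$ satisfies
\[
\frac1{|\Lambda_L|}\sum_{x,y\in\Lambda_L}\gamma(x,y)\ge c_g\,|\Lambda_L|\ .
\]
Thus the constant one-particle state is macroscopically occupied.
\end{theorem}

\begin{proof}
Take $\mu_0=\mu_+$. Choose $\kappa'>\kappa_*$ and $0<\theta<1/4$ with $\kappa'<(1-2\theta)^d(1+\varepsilon)\kappa_*$, and put $\ell_1=(1-2\theta)\ell$. Let $A$ be as in Lemma~\ref{lem:tunnel}.

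\emph{Step 1: good blocks.} By Lemma~\ref{lem:cells}, we can couple $V$, cell by cell, with a Poisson process of intensity $\kappa'\ell_1^{-d}$ so that every cell containing a Poisson point is a well. Join Poisson points at $\alpha$-distance at most $\ell_1$. The centres of the corresponding wells then have $\alpha$-distance at most $(1-\theta)\ell$.

Tile $\R^d$ by blocks of side $b\ell_1$, indexed by $\Z^d$, where $b\ge4A$. A block is \emph{good} if the event $U_b$, scaled by $\ell_1$ and translated to the block, occurs, and if \eqref{eq:tunnel} holds for all pairs with $\alpha(x-y)\le(1-\theta)\ell$ within distance $21b\ell_1$ of the block. In units of blocks, goodness has a range of dependence that is independent of $b$ and $g$. Its probability is as close to one as we like if $b$, and then $\ell$, is large. By \cite{LSS}, we can fix $b$ so that, for small $g$, the good blocks contain the open sites of the percolation in Lemma~\ref{lem:routes}.

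For each good block $X$, pick a Poisson point in it that starts a path of diameter at least $b\ell_1$. Let $z(X)$ be the centre of its well. A site equals $z(X)$ for at most $2^d$ blocks. If $X,X'$ are good and $|X-X'|\le2$, their points are connected within distance $20b\ell_1$ of $X$. A shortest connection has a bounded number of steps, since its nonconsecutive points are not joined. Allowing repetitions, we fix a chain of exactly $M_1=M_1(b)$ steps between centres that leads from $z(X)$ to $z(X')$. Each step satisfies \eqref{eq:tunnel}.

\emph{Step 2: weights.} Let $\tau=A\ell+2$. Let $\mathcal P_{zz'}$ consist of all paths in $B_{2A\ell}(z)$ that equal $z$ on $[0,1]$ and $z'$ on $[\tau-1,\tau]$. If $z'$ is the centre of the well $\mathsf C$, then for $t\le\tau$
\[
e^{-th_{\mathsf C}}(z',z')\ge r^{-d}e^{-\mu_+\tau}=g^{o(1)}\ .
\]
A path may tunnel as in \eqref{eq:tunnel} and then wait in the well of $z'$. Therefore
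\begin{equation}\label{eq:Z}
Z_{zz}\ge g^{o(1)}\ ,\qquad Z_{zz'}\ge g^{2-\theta+o(1)}\quad\text{for each step of a chain}\ .
\end{equation}

\emph{Step 3: random sequences of centres.} Let $n=\lfloor L/(10b\ell_1)\rfloor$ and $J=\lceil g^{-1+\theta/2}\rceil$. Divide $m=4nM_1J$ time steps into consecutive \emph{windows} of $J$ steps. Take $X$, $v$ and a random route as in Lemma~\ref{lem:routes}. Stage $i$ consists of the windows numbered $M_1t_i+1,\dots,M_1t_{i+1}$. In its first $M_1$ windows we follow the chain from $z(Y_i)$ to $z(Y_{i+1})$, making one step per window at an independent, uniformly chosen time. At all other times the sequence stays where it is. This defines $(z_0,\dots,z_m)$ with $z_0=z(X)$ and $z_m=z(X+v)$.

Condition on the routes of two independent copies. The windows are then independent. In a given window, the two copies make their chain steps at the same time with probability at most $1/J$. By \eqref{eq:Z}, the expectation of the product of the $\vartheta_k$ over one window is at most
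\begin{equation}\label{eq:window}
\big(1+g^{1-o(1)}\big)^J\Big(1+\frac{g^{-1+\theta-o(1)}}J\Big)\le\exp\big(g^{\theta/3}\big)\ .
\end{equation}
The product equals one unless the window belongs to stages $i,i'$ of the two copies with $|Y_i-Y'_{i'}|\le50$. In that case $|i-i'|\le50$, and the index $i$ is counted by $O$. A stage has at most $5M_1$ windows. Hence, for small $g$,
\[
\mathrm E\prod_k\vartheta_k\le\mathrm E\exp\big(5M_1g^{\theta/3}O\big)\le100\ .
\]

\emph{Step 4: condensation.} Proposition~\ref{prop:second} shows that $\ip{a_x^*\Psi}{e^{-m\tau K}a_y^*\Psi}\ge1/100$ for at least $cn^{2d}$ pairs $(x,y)$, with the same $m$ for all of them. The pairs do not depend on $\mu$. For all other pairs this quantity is nonnegative. Since $K\ge0$,
\[
cn^{2d}\le\Big\|\sum_{x\in\Lambda_L}a_x^*\Psi\Big\|^2=\sum_{x,y\in\Lambda_L}\gamma(x,y)+|\Lambda_L|\ .\qedhere
\]
\end{proof}

\section{The critical density}\label{sec:density}

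We finally pass to the canonical ensemble and prove \eqref{eq:main}.

\begin{theorem}[Phase boundary]\label{thm:density}
Let $d\ge2$ and $W,\delta>0$. There is $g_0>0$ such that the following holds for all $0<g<g_0$. Let $N_L/|\Lambda_L|\to\rho\in(0,\infty)$, and let $\gamma_L$ be the one-particle density matrix of the $N_L$-particle ground state of $H_{\Lambda_L}$.
\begin{enumerate}[(i)]
\item If $\rho\le g^{-1}(\ln(1/g))^{-d-\delta}$, then almost surely $\lim_{L\to\infty}\|\gamma_L\|/N_L=0$.
\item If $\rho\ge g^{-1}(\ln(1/g))^{-d+\delta}$, then almost surely $\liminf_{L\to\infty}\|\gamma_L\|/N_L>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\varepsilon=1/2$. We first show that almost surely, for $\mu=\mu_\pm$ and all large $L$, the particle number $N$ of a ground state satisfies
\begin{equation}\label{eq:dens}
g^{-1}\ell^{-d-\delta/2}\le N/|\Lambda_L|\le g^{-1}\ell^{-d+\delta/2}\ .
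\end{equation}
Trace Lemma~\ref{lem:apriori}(ii) against the spectral projection of $h_{\Lambda_L}$ up to an energy $E<\mu$. This gives $2gN\ge(\mu-E)\cN_{\Lambda_L}(E)$. For $E=(1-\delta')\mu$, \eqref{eq:lifshitz} yields $\cN(E)=\ell^{-d(1-\delta')^{-d/2}+o(1)}$. The lower bound follows for small $\delta'$.

For the upper bound take $\mu_0=\mu$. Call $x$ exceptional if $B_{R^7}(x)$ contains a deep site, or if the event of Lemma~\ref{lem:islands} or of Lemma~\ref{lem:green}, translated to $x$, fails. This has probability at most $R^C\ell^{-d}$. If $x$ is not exceptional, then $h_D\ge\mu+\eta$ for $D=\Lambda_L\cap B_{R^7}(x)$. Since $\sqrt\rho$ is a subsolution,
\[
\sqrt{\rho_x}\le\sum_{u\in D,\ v\in\Lambda_L\setminus D,\ u\sim v}(h_D-\mu)^{-1}(x,u)\sqrt{\rho_v}\le g^{-1/2}\ell^{-d}\ .
\]
At exceptional sites $\rho_x\le2/g$. The ergodic theorem completes the proof of \eqref{eq:dens}.

By Lemma~\ref{lem:convex}, the canonical ground state is the ground state at some $\mu_L>0$ with positive gap. The particle number is monotone in $\mu$. In case (ii), \eqref{eq:dens} therefore gives $\mu_L\ge\mu_+$ for large $L$, and Theorem~\ref{thm:bec} applies.

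In case (i) we have $\mu_L\le\mu_-$ for large $L$, but $\mu_L$ is random. Fix $k$ and cover $[0,\mu_-]$ by finitely many intervals $\mathcal I\subset[0,\mu_-]$ of small length. Call $x$ \emph{safe} for $\mathcal I$ if it is $k$-regular at both ends of $\mathcal I$, and if $B=B_{L_k}(x)$ has no kink in $\mathcal I$. By Proposition~\ref{prop:msa} and Lemma~\ref{lem:wegner}, this fails with probability at most $3\cdot2^{-2^k}$ when the intervals are short enough.

Between kinks, $G_B(x,u;t)$ is $e^{\mu t}$ times a nonnegative function independent of $\mu$. Hence $T_B(x,u)$ is convex in $\mu$. So if $\mu_L\in\mathcal I$, $x$ is safe and $B\subset\Lambda_L$, then \eqref{eq:SLgamma} gives $\gamma_L(x,y)\le2g^{-1}e^{-m_k}$ for all $y\notin B$. Applying the ergodic theorem to each of the intervals, we obtain almost surely
\[
\limsup_{L\to\infty}\frac{\|\gamma_L\|^2}{|\Lambda_L|^2}\le\limsup_{L\to\infty}\frac1{|\Lambda_L|^2}\sum_{x,y}\gamma_L(x,y)^2\le\frac4{g^2}\big(e^{-2m_k}+3\cdot2^{-2^k}\big)\ .
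\]
Letting $k\to\infty$ proves (i).
\end{proof}

\begin{remark}
The condensate of \cite{Sz,BKP} occupies a single well, and it requires an interaction that vanishes as the volume grows. The condensate of Theorem~\ref{thm:bec} is of a different kind: it is extended, and it is held together by tunnelling. Theorem~\ref{thm:density} shows that at fixed $g$ and $\rho$ the two are separated by an insulating regime. There, in contrast to \cite{BKPS}, no one-particle state at all is macroscopically occupied.
\end{remark}

\begin{remark}
A mean-field treatment cannot locate the transition. On a box, the Hartree minimizer is strictly positive for every density, and the associated product state is always fully condensed. The boundary \eqref{eq:mupm} comes from the integer nature of the particle number. The factor $2$ in $\ell=2\ln(1/g)$ appears on one side through the susceptibility $g^{-2}$ in \eqref{eq:Tbound}. On the other side it appears through the condition $g/Z_{zz'}\ll J\ll1/g$ in \eqref{eq:window}.
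\end{remark}

\begin{remark}
Our results concern the lattice model. Proposition~\ref{prop:SL} uses that the interaction is on-site, and Lemma~\ref{lem:wegner} uses that the potential has a density. The continuum gas among hard obstacles, for which we expect the same criterion, is not covered. We also do not show that there is only one transition between $\mu_-$ and $\mu_+$.
\end{remark}

\end{document}
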